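\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}\def\P{\mathbb{P}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}
\def\var{\operatorname{Var}}\def\KL{\operatorname{KL}}\def\val{\operatorname{val}}
\def\diag{\operatorname{diag}}\def\cE{\mathcal{E}}

\begin{document}
\title[Free Energy for Low-Autocorrelation Sequences]{High-Temperature Free Energy for Low-Autocorrelation Binary Sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider sequences $\sigma\in\{\pm1\}^N$ with the energy
$H_N=N^{-1}\sum_{k\neq0}c_k^2$, where the $c_k$ are the periodic or the aperiodic autocorrelations of $\sigma$. This is Bernasconi's model of a glass without disorder. For inverse temperatures below an absolute constant, we prove that its free energy converges and coincides with that of a spherical model. In the periodic case the limit is the explicit formula predicted by Marinari, Parisi and Ritort in 1994. It follows that the periodic model has a phase transition. We also determine the exponential order of the number of sequences whose merit factor exceeds a given level slightly above $1$. The proof combines a reduction of balanced index vectors, which comes from the study of random Toeplitz matrices, with a Poincar\'e inequality for convex energies on the discrete cube.
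\end{abstract}
\maketitle

\section{Introduction and main results}

Binary sequences with small autocorrelations are used in radar and communication, and they are the coefficient sequences of the Littlewood polynomials of small $L^4$ norm; see the survey \cite{J}. Golay \cite{Go} estimated how many such sequences exist by treating the autocorrelations as independent. Bernasconi \cite{Be} turned the question into a spin system, which contains no randomness and yet behaves like a glass in simulations. Through the work of Bouchaud and M\'ezard \cite{BM} and of Marinari, Parisi and Ritort \cite{MPR} it became a basic example of self-induced disorder. The paper \cite{MPR} predicts an exact formula for the free energy of the periodic model at high temperature. As far as we know, neither this formula nor the existence of the limit has been proved at any positive inverse temperature. We prove both on an interval of temperatures.

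The rigorous literature mostly concerns uniformly random sequences. Borwein and Lockhart \cite{BL} proved a law of large numbers for the energy. Liu, Sun and Wang \cite{LSW}, in their study of Toeplitz and Hankel matrices, obtained a central limit theorem for sums of products over the solutions of a linear equation, which covers the aperiodic energy. Katz and Ramirez \cite{KR} found the limits of all its standardized moments. These results describe deviations of order $\sqrt N$, whereas the free energy is governed by deviations of order $N$. At the opposite extreme, the preprint \cite{OA} announces ultraflat Littlewood polynomials, and thus sequences of energy $o(N)$.

A second line of work compares deterministic matrices with Haar distributed ones. Universality of iterative algorithms, run for a bounded number of steps, was proved by Dudeja, Lu and Sen \cite{DLS}, by Wang, Zhong and Fan \cite{WZF}, and by Gorini, Jones, Kunisky and Pesenti \cite{GJKP}. It was transferred to convex minimization in \cite{DSL}. For quadratic energies with Haar distributed eigenvectors, the high-temperature free energy was found by Bhattacharya and Sen \cite{BS}. Our energy is quartic and deterministic, and the quantity to be compared is the partition function.

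We treat two models together. Let $M=N$ (the \emph{periodic} model) or $M=2N$ (the \emph{open} model). Regard $x=(x_0,\dots,x_{N-1})\in\R^N$ as a vector indexed by $\Z_M$, padded with zeros, and put
\[
c_k(x)=\sum_{j\in\Z_M}x_jx_{j+k},\qquad H_N(x)=\frac1N\sum_{k\in\Z_M\setminus\{0\}}c_k(x)^2,\qquad
Z_N(\beta)=\E\, e^{-\beta H_N(\sigma)},
\]
where $\sigma$ is uniform on $\{\pm1\}^N$. In the open model $N/H_N(\sigma)$ is Golay's \emph{merit factor}. Write $e(s)=e^{2\pi is}$ and let $U=(M^{-1/2}e(pj/M))_{p,j\in\Z_M}$ be the Fourier matrix. If $|x|^2=N$, then
\begin{equation}\label{energy}
H_N(x)+N=\frac1N\sum_{j_1-j_2+j_3-j_4\equiv0}x_{j_1}x_{j_2}x_{j_3}x_{j_4}=\frac MN\sum_{p\in\Z_M}|(Ux)_p|^4 .
\end{equation}
Marinari, Parisi and Ritort replaced $U$ by a random unitary matrix, and supported the result by a formal expansion in $\beta$. In our normalization it reads as follows.

\medskip\noindent{\bf Prediction} (\cite{MPR}). {\it In the high-temperature phase of the periodic model, $N^{-1}\log Z_N(\beta)$ converges to}
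\begin{equation}\label{mpr}
\varphi_{\rm per}(\beta)=\frac12\min_{\lambda\in\R}\log\int_0^\infty\exp\big(-s-2\beta(s-1)^2+\lambda(s-1)\big)\,ds .
\end{equation}

For a partition $\mathcal B$ of $\{0,\dots,N-1\}$ into intervals, let $\mathbb S_{\mathcal B}$ be the set of $x\in\R^N$ with $\sum_{j\in B}x_j^2=|B|$ for all $B\in\mathcal B$. Let $Z^{\mathcal B}_N(\beta)$ be the average of $e^{-\beta H_N}$ over this product of spheres. Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $\beta_0>0$ such that, in both models, the limit
\[
\varphi(\beta)=\lim_{N\to\infty}N^{-1}\log Z_N(\beta)
\]
exists and is continuously differentiable for $0\le\beta\le\beta_0$. On this interval:

{\rm(i)} In the periodic model, $\varphi=\varphi_{\rm per}$.

{\rm(ii)} In both models, $\varphi(\beta)=\lim N^{-1}\log Z_N^{\mathcal B}(\beta)$ for any partitions $\mathcal B=\mathcal B_N$ with $\min|B|\ge\sqrt N$ and $\max|B|=o(N)$.
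\end{theorem}

No arithmetic condition is placed on $N$. The theorem has two consequences.

\begin{coro}\label{count}
In both models there is $u_0<1$ such that for $u_0<u<1$,
\[
\#\{\sigma\in\{\pm1\}^N: H_N(\sigma)\le uN\}=2^Ne^{-NI(u)+o(N)},
\]
where $I(u)=\max_{0\le\beta\le\beta_0}(-\beta u-\varphi(\beta))>0$. In the open model this is the number of sequences of merit factor at least $1/u$.
\end{coro}

\begin{coro}\label{transition}
The periodic model has a phase transition: no subsequential limit of the functions $N^{-1}\log Z_N$ is real analytic on $(0,\infty)$.
\end{coro}

\begin{remark}[on the range of temperatures]
Our $\beta_0$ is small. Formula \eqref{mpr} is expected to hold down to the glass transition. We do not prove this, nor do we locate the singularity in Corollary \ref{transition}. Some restriction is necessary, since the proof of that corollary shows that \eqref{mpr} fails for large $\beta$.
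\end{remark}

Our starting point is the method of \cite{LSW}. There two balanced vectors that share an index are merged into one, and a count of degrees of freedom disposes of the clusters that cannot be merged further. We show that this reduction survives when $U$ is replaced by \emph{any} sufficiently delocalized rotation of $U$. Since the reduction only sees polynomials of bounded degree, we approximate the Gibbs measure by a bounded number of steps of a Markov chain, and these steps by polynomials. All the rotations then have the same free energy, and averaging over them produces the spherical model. The plan of proving universality through an algorithm and its polynomial approximations goes back to \cite{BLM}; see also \cite{DSL}.

Section \ref{diagrams} contains the reduction, and Section \ref{expectation} extends it from polynomials to Lipschitz maps. The Poincar\'e inequality is proved in Section \ref{covariance} and the Markov chain is studied in Section \ref{entropy}. Section \ref{free} completes the proofs, and Section \ref{extension} treats Boolean functions.

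\section{Sums associated with balanced diagrams}\label{diagrams}

Throughout, $|\cdot|$ is the Euclidean norm, $\|\cdot\|_q$ the $\ell^q$ norm and $\|\cdot\|$ the operator norm. The letter $C$ denotes absolute constants, and a subscript indicates dependence on a parameter. Put $\Lambda=\diag(e(j/M))_{j\in\Z_M}$.

\begin{definition}
A sequence of matrices $W=UO$, with $O$ real orthogonal of order $M$, is \emph{admissible} if

(A1) for large $N$ and all $j$, \ $\max_p|\sqrt MW_{pj}|\le\log M$ and $M^{-1}\sum_p|\sqrt MW_{pj}|^8\le10^8$;

(A2) in the open model, $\|O\Lambda-\Lambda O\|\to0$.

\noindent A quantity has a \emph{universal limit} if it converges to the same number along all admissible sequences of the given model.
\end{definition}

Clearly $W=U$ is admissible, and always $W_{-p,j}=\overline{W_{pj}}$. Set $Q_W(x)=\sum_p|(Wx)_p|^4$. Most of the paper is devoted to the following statement.

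\begin{theorem}\label{universal}
There is $b_0>0$ such that $\Phi_N(b)=N^{-1}\log\E e^{-bQ_W(\sigma)}$ has a universal limit $\Phi(b)$ for $0\le b\le b_0$. The function $\Phi$ is continuously differentiable, and $\Phi'(0)=-\lim N^{-1}\E Q_U(\sigma)$.
\end{theorem}

\begin{definition}\label{defdiagram}
A \emph{balanced diagram} $\Gamma$ is a finite connected bipartite multigraph, possibly a single vertex, in which all degrees are even. Its two kinds of vertices are called \emph{sites} and \emph{modes}. Each edge $a$ carries a sign $s_a$ and an integer $r_a$, and each site $v$ carries an integer $r_v$. The signs at every mode sum to zero. In the periodic model all $r_a$ and $r_v$ vanish. We put
\[
\val(\Gamma)=\frac1M\sum_{(j_v),(p_m)}\ \prod_{v}e(r_vj_v/M)\prod_{a=\{m,v\}}W_{s_ap_m+r_a,\,j_v},
\]
where the labels $j_v$ of the sites and $p_m$ of the modes run independently over $\Z_M$.
\end{definition}

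When $W=U$, the sum over $p_m$ forces the labels around $m$ to satisfy $\sum s_aj_v\equiv0$. They then form a balanced vector in the sense of \cite{LSW}. The next bound is a special case of those in \cite{MS}.

\begin{lemma}\label{euler}
Take a connected multigraph with even degrees, loops being allowed. Attach an $M\times M$ matrix $T_a$ to each edge $a=(u,v)$, and a function $w_v$ with $|w_v|\le1$ to each vertex. Fix the label of one vertex and sum $\prod_a(T_a)_{j_uj_v}\prod_vw_v(j_v)$ over the other labels. The result has modulus at most $\prod_a\|T_a\|$.
\end{lemma}

\begin{proof}
Follow an Euler circuit from the fixed vertex, and give each visit its own label. Force the labels $j,j'$ of two successive visits to a vertex to agree by inserting the factor $\E\eta_j\eta_{j'}$, with a fresh vector $\eta$ of independent random signs. The sum becomes the expectation of a diagonal entry of a product. The factors of this product are the $T_a$ or their transposes, and diagonal matrices of norm at most $1$.
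\end{proof}

\begin{lemma}\label{reduction}
For every balanced diagram $\Gamma$, $\val(\Gamma)$ has a universal limit.
\end{lemma}

\begin{proof}
We use induction on the number $n$ of edges. A single mode has value $1$, and a single site has value $\mathbf1(r_v=0)$ for large $M$. Let $n>0$.

\textbf{Case I: all degrees are at least four.} There are at most $n/4$ sites and at most $n/4$ modes. By (A1), $|\val(\Gamma)|\le M^{-1}M^{n/2}(M^{-1/2}\log M)^n\to0$.

\textbf{Case II: some mode has degree two.} Summation over its label gives
\[
\sum_pW_{p+r,i}W_{-p+r',j}=(O^T\Lambda^{r+r'}O)_{ij}.
\]
This matrix is within $o(1)$ of $\Lambda^{r+r'}$ in norm, by (A2) or because $r=r'=0$. Regard it as sitting on a single edge, and replace it by $\Lambda^{r+r'}$. By Lemma \ref{euler} the value changes by $o(1)$. The mode has now disappeared, its neighbours are identified if they were distinct, and we have a balanced diagram with $n-2$ edges.

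\textbf{Case III: some site $v$ has degree two.} This is the reduction step of \cite{LSW}. Let the two edges carry $(s,r)$ and $(s',r')$, and lead to modes labelled $p$ and $p'$. Summation over $j_v$ gives the $(sp+r,s'p'+r')$ entry of $UO\Lambda^{r_v}O^TU^T$. As before we may replace this matrix by $U\Lambda^{r_v}U^T$, whose entry is the indicator of
\begin{equation}\label{constraint}
sp+s'p'+r+r'+r_v\equiv0\pmod M.
\end{equation}
If the two modes are distinct, solve \eqref{constraint} for $p'$. This merges them, and multiplies the signs at the second by $-ss'$. The signs at the new mode sum to $-s+(-ss')(-s')=0$, so we again have a balanced diagram with $n-2$ edges. If the modes coincide and $s=-s'$, then \eqref{constraint} is the constant factor $\mathbf1(r+r'+r_v=0)$ for large $M$, and $v$ is deleted. If they coincide and $s=s'$, then at most two values of $p$ contribute, and the value is at most $2/M$ by Lemma \ref{euler}.
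\end{proof}

\section{Mathematical expectation}\label{expectation}

In this section we show that a bounded number of Lipschitz operations on Gaussian noise produces universal averages. Let $\xi^1,\xi^2,\dots$ be independent standard Gaussian vectors in $\R^M$.

\begin{definition}
A \emph{field} is an expression, not depending on $M$ or $W$, built from the $\xi^l$ by finitely many operations of the following kinds.

(O1) $X\mapsto(\chi(j/M)X_j)_j$, where $\chi$ is a real trigonometric polynomial, constant in the periodic model.

(O2) $(X^1,\dots,X^k)\mapsto(\phi(X^1_j,\dots,X^k_j))_j$, where $\phi:\R^k\to\R$ is odd and $C^1$.

(O3) $X\mapsto W^*\omega(WX)$, where $\omega:\C\to\C$ is $C^1$, commutes with rotations and conjugation, and is applied coordinatewise.

The field is \emph{polynomial} if all $\phi$ and $\omega$ are polynomial maps of the real coordinates, and \emph{Lipschitz} if they all have bounded derivatives. A random vector $X=X_{M,W}(\xi)$ is \emph{approximable} if for every $\varepsilon>0$ there is a Lipschitz field $Y$ such that $\limsup M^{-1}\E|X-Y|^2\le\varepsilon$ along every admissible sequence.
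\end{definition}

Fields are real, because $(WX)_{-p}=\overline{(WX)_p}$. They are odd functions of $\xi$, and hence centred.

\begin{theorem}\label{averages}
Let $X$ be approximable, and let $f:\C\to\R$ be smooth and radial with bounded Hessian. Then $M^{-1}\sum_pf((WX)_p)$ converges in $L^1$ to a constant, which is the same for all admissible sequences.
\end{theorem}

We first approximate Lipschitz fields by polynomial ones. Since $W$ is not uniformly bounded on $\ell^q$ for $q>2$, we measure the error by Schatten norms of the Jacobian.

\begin{lemma}\label{approx}
For every Lipschitz field $X$ and $\varepsilon>0$ there is a polynomial field $Y$ with $M^{-1}\E|X-Y|^2\le\varepsilon$ for all $M$ and all $W=UO$.
\end{lemma}

\begin{proof}
For a family of odd $C^1$ maps $X=X_{M,W}(\xi)$ with Jacobian $J_X$, put
\[
[X]_q=\sup_{M,W}\big(M^{-1}\E\operatorname{tr}(J_XJ_X^T)^{q/2}\big)^{1/q},\qquad q\ge2.
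\]
Let $\mathcal X$ be the space of families for which all $[X]_q$ are finite, with the topology that these norms define. We use the Gaussian inequality $\E|g-\E g|^q\le C_q\E|\nabla g|^q$ \cite{Pi}, and the bound $\sum_jB_{jj}^{q/2}\le\operatorname{tr}B^{q/2}$ for $B\succeq0$. They give
\begin{equation}\label{lq}
M^{-1}\E\|X\|_q^q+M^{-1}\E\|WX\|_q^q\le C_q[X]_q^q .
\end{equation}
Up to unitary factors, a polynomial operation multiplies Jacobians by block diagonal matrices whose entries are polynomials in the coordinates of $X$ or $WX$. By \eqref{lq} and H\"older's inequality for Schatten norms, polynomial operations therefore act continuously on $\mathcal X$. In particular they preserve the closure $\mathcal P$ of the set of polynomial fields.

We show by induction on the number of operations that every Lipschitz field lies in $\mathcal P$; by \eqref{lq} this proves the lemma. Let $X^1,\dots,X^k\in\mathcal P$ be Lipschitz fields, and write $\mathbf X=(X^1,\dots,X^k)$. Their Jacobians are uniformly bounded in operator norm. By Gaussian concentration, all coordinates of $X^l$ and $WX^l$ are uniformly subgaussian.

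If $\phi$ is $C^1$ with bounded gradient, there are polynomials $P_n$ such that
\[
\sup_xe^{-\varepsilon|x|^2}|\nabla\phi(x)-\nabla P_n(x)|\to0\qquad\text{for every }\varepsilon>0.
\]
Indeed, cut $\phi$ off smoothly at a large radius, periodize, approximate in $C^1$ by a trigonometric polynomial, and take a Taylor polynomial of the latter. We may replace $P_n$ by its odd part when $\phi$ is odd. Then $P_n(\mathbf X)\in\mathcal P$, and
\[
[\phi(\mathbf X)-P_n(\mathbf X)]_q^q\le C_{\mathbf X,q}\sup_{M,W,j}\E|(\nabla\phi-\nabla P_n)(\mathbf X_j)|^q\to0 .
\]
Thus $\phi(\mathbf X)\in\mathcal P$. The same argument applies to (O3), where we average the approximating polynomials over the group generated by rotations and conjugation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{averages}]
We claim that $M^{-1}\E\,X\cdot Y$ has a universal limit for polynomial fields $X,Y$. A polynomial $\omega$ in (O3) is a real combination of the monomials $z^{k+1}\bar z^k$, each of which produces
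\[
\sum_pW_{-p,j}\Big(\sum_iW_{pi}X_i\Big)^{k+1}\Big(\sum_iW_{-p,i}X_i\Big)^k .
\]
This is a mode with $k+1$ edges of each sign. Expanding all operations, we write $X\cdot Y$ as a fixed linear combination of sums over labellings of bipartite trees. The sites carry factors $e(rj/M)$ and $\xi^l_j$. Since every $\phi$ is odd, the degree of a site plus its number of Gaussian factors is even. Wick's formula pairs the Gaussian factors and identifies their sites, after which all degrees are even. Hence $M^{-1}\E\,X\cdot Y$ is a fixed linear combination of values of balanced diagrams, and Lemma \ref{reduction} proves the claim.

By Lemma \ref{approx} the claim extends to Lipschitz fields. For these, the Gaussian Poincar\'e inequality also gives $\var(M^{-1}X\cdot Y)=O(1/M)$. View $\nabla f$ as complex valued and let $\omega(z)=\int_0^1\nabla f(sz)\,ds$. Then
\[
\sum_pf((WX)_p)=Mf(0)+X\cdot W^*\omega(WX),
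\]
which proves the theorem for Lipschitz fields. The general case follows, because replacing $X$ by $Y$ changes the left side by at most $C_f|X-Y|(|X|+|Y|)$.
\end{proof}

\section{Covariance}\label{covariance}

In this section we prove a Poincar\'e inequality for a truncation of $Q_W$. Let $\sigma^i$ denote $\sigma$ with its $i$-th sign flipped, and put $\Delta_iu(\sigma)=u(\sigma^i)-u(\sigma)$.

\begin{definition}
For a function $V$ on a discrete cube, let $\Theta^V(\sigma)$ be the symmetric matrix with zero diagonal and off-diagonal entries $\frac14\sigma_i\sigma_j\Delta_i\Delta_jV(\sigma)$. We call $V$ \emph{$\delta$-tame} if, for every $\sigma$, we have $\Theta^V(\sigma)\succeq-\delta I$ and each row of $\Theta^V(\sigma)$ has Euclidean norm at most $\delta$.
\end{definition}

The parameter $\delta$ is subadditive and positively homogeneous in $V$. It is unchanged by adding a linear function, and it does not increase when some spins are fixed. No upper bound on the eigenvalues of $\Theta^V$ is required, which is essential for a quartic energy. The next lemma uses the Bochner method of Boudou, Caputo, Dai Pra and Posta \cite{BCDP}. For a spectral gap under a two-sided bound on the discrete Hessian, see \cite{A2}.

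\begin{lemma}\label{poincare}
Let $V$ be $\frac1{10}$-tame, and let $\langle\cdot\rangle$ denote the mean under $\mu\propto e^{-V}$. For every function $v$,
\[
\var_\mu(v)\le\frac98\sum_i\langle\var_iv\rangle,
\]
where $\var_i$ is the conditional variance given all spins except $\sigma_i$.
\end{lemma}

\begin{proof}
Put $\kappa_i=e^{-\Delta_iV/2}$ and $Lu=\sum_i\kappa_i\Delta_iu$. This generator is irreducible and reversible for $\mu$. For $i\ne j$ the weight
\[
\mu(\sigma)\kappa_i\kappa_je^{-\Delta_i\Delta_jV/4}=\big(\mu(\sigma)\mu(\sigma^i)\mu(\sigma^j)\mu(\sigma^{ij})\big)^{1/4}
\]
does not depend on $(\sigma_i,\sigma_j)$. The sum of $\Delta_iu\,\Delta_ju$ over the four values of this pair is $(\Delta_i\Delta_ju)^2\ge0$. Hence, with $y_i=\kappa_i\Delta_iu$,
\[
\langle(Lu)^2\rangle\ge\Big\langle\sum_iy_i^2+\sum_{i\ne j}\big(1-e^{-\sigma_i\sigma_j\Theta^V_{ij}}\big)y_iy_j\Big\rangle .
\]
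Now $|1-e^{-s}-s|\le s^2$ for $|s|\le1$, and a symmetric matrix with absolute row sums at most $10^{-2}$ has norm at most $10^{-2}$. Therefore
\[
\langle(Lu)^2\rangle\ge\big(1-10^{-1}-10^{-2}\big)\sum_i\langle y_i^2\rangle\ge\frac89\sum_i\langle(\Delta_iu)^2\rangle,
\]
where the last step uses $\mu(\sigma)\kappa_i^2=\mu(\sigma^i)$.

Choose $u$ with $-Lu=v-\langle v\rangle$, and let $q_i$ be the conditional probability of $\sigma_i=1$ given the other spins. Since $\var_iv=q_i(1-q_i)(\Delta_iv)^2$,
\begin{align*}
\var_\mu(v)=\frac12\sum_i\langle\kappa_i\Delta_iu\,\Delta_iv\rangle
&=\sum_i\big\langle\sqrt{q_i(1-q_i)}\,\Delta_iu\,\Delta_iv\big\rangle\\
&\le\Big(\frac98\var_\mu(v)\Big)^{1/2}\Big(\sum_i\langle\var_iv\rangle\Big)^{1/2}.\qedhere
\end{align*}
\end{proof}

The function $Q_W$ is not tame with a bounded parameter, because of sequences with large Fourier coefficients. We therefore split it into convex layers and modify each layer. Put
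\[
\rho(u)=\log(1+e^u),\qquad r(z)=\sqrt{1+|z|^2},\qquad f_t(z)=\rho(r(z)-t)^2\quad(t\ge0).
\]
The function $\sqrt{f_t}$ is convex and $1$-Lipschitz, $\log f_t$ is $2$-Lipschitz, and $f_t\le e^{2(r-t)}$. Moreover
\begin{equation}\label{deriv}
|\nabla^kf_t|\le C\min(1,f_t),\qquad k=2,3,4.
\end{equation}
This follows from the chain rule: at $u=r-t$ we have $|(\rho^2)^{(k)}|\le C\min(1,\rho^2)$ for $k=2,3,4$ and $(\rho^2)'\le Cr\min(1,\rho^2)$, while $|\nabla^kr|\le Cr^{1-k}$. Since $12\int_0^\infty t(r-t)_+^2dt=r^4$,
\[
f_*(z):=|z|^4-12\int_0^\infty tf_t(z)\,dt=1-2r^2-12\int_{-\infty}^r(r-u)\big(\rho(u)^2-u_+^2\big)\,du .
\]
The function $\rho(u)^2-u_+^2$ and its derivatives decay exponentially as $|u|\to\infty$. Thus $f_*$ is smooth and radial, and its derivatives of orders $2,3,4$ are bounded.

Fix a smooth $\psi$ with $\psi(0)=0$ such that $\psi'$ is concave, equals $2u$ on $[0,1]$, and is constant on $[2,\infty)$. Put $L_t=e^{12-2t}$ and $\Psi_t(s)=L_t\psi(\sqrt{s/L_t})$. Then $\Psi_t$ is increasing and concave, $\Psi_t(s)=s$ for $s\le L_t$, and
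\begin{equation}\label{psi}
\Psi_t'(s)\le C\min\big(1,\sqrt{L_t/s}\big),\qquad s|\Psi_t''(s)|\le\Psi_t'(s).
\end{equation}
Write $F_t(x)=\sum_pf_t((Wx)_p)$ and $\cE_t=F_t/M$, and define $F_*$ in the same way from $f_*$. For fixed $K\ge1$ the \emph{truncated energy} is
\[
G=F_*+12\int_0^Kt\,G_t\,dt,\qquad G_t=M\Psi_t(\cE_t).
\]
It is even, and $G\le Q_W$. On $[-1,1]^N$ we have
\begin{equation}\label{crude}
\cE_t\le C,\qquad|\nabla F_t|^2\le4M\cE_t,\qquad\|\nabla^2F_t\|\le C,\qquad|G|\le C_KN.
\end{equation}
Each $G_t$ is convex, because $\psi$ is convex and increasing, and $\sqrt{F_t}$ is the Euclidean norm of a vector of nonnegative convex functions.

\begin{lemma}\label{tame}
There is an absolute constant $C_1$ such that for every $K$, every admissible sequence and all large $N$, the function $G$ is $C_1$-tame and satisfies $\sum_i(\Delta_iG)^2\le C_1N$.
\end{lemma}

\begin{proof}
Fix $\sigma$ and $t\le K$, and drop $t$ from $F_t$, $\cE_t$ and $\Psi_t$. Put $a_p=\min(1,f_t((W\sigma)_p))$ and $m=M^{-1}\sum_pa_p$, so that $m\le\min(1,\cE)$. Moving two coordinates of $\sigma$ within $[-1,1]$ changes each $a_p$ by a bounded factor. By (A1) and H\"older's inequality,
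\begin{equation}\label{holder}
\sum_pa_p|W_{pi}|^2\le Cm^{3/4},\qquad\sum_pa_p|W_{pi}|^4\le Cm^{1/2}/M .
\end{equation}
Taylor's formula and \eqref{deriv} now give $\partial_i^2F\le Cm^{3/4}$ and, for $i\ne j$,
\begin{gather*}
-\tfrac12\sigma_i\Delta_iF=\partial_iF+d_i\quad\text{with }|d_i|\le Cm^{3/4},\\
\Theta^F_{ij}=\partial_i\partial_jF-\sigma_i\partial_i^2\partial_jF-\sigma_j\partial_i\partial_j^2F+O(m^{1/2}/M).
\end{gather*}
For fixed $i$, the vector $(\partial_i^2\partial_jF)_j$ is a restriction of $\operatorname{Re}W^*y$ for some $y$ with $|y_p|\le Ca_p|W_{pi}|^2$. By \eqref{holder} its squared norm is at most $Cm^{1/2}/M$. Therefore, off the diagonal, $\Theta^F$ and $\nabla^2F$ differ by at most $Cm^{1/4}$ in Hilbert--Schmidt norm. In particular
\begin{equation}\label{differences}
\sum_i(\Delta_iF)^2\le CM,\qquad\sum_{j:j\ne i}(\Delta_i\Delta_jF)^2\le C .
\end{equation}
The same computation with $a_p=1$ shows that $F_*$ is $C$-tame and satisfies \eqref{differences}.

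Next put $u_i=\Delta_iF$ and $w_{ij}=\Delta_i\Delta_jF$. Expanding $\Psi$ at $\cE$ gives
\[
\Delta_i\Delta_jG_t=\Psi'w_{ij}+\frac{\Psi''}Mu_iu_j+O_K\Big(\frac{|w_{ij}|(|u_i|+|u_j|+1)}M+\frac{|u_iu_j|(|u_i|+|u_j|)}{M^2}\Big).
\]
By \eqref{differences} the error has Hilbert--Schmidt norm $O_K(M^{-1/2})$. We compare the main terms with
\[
B=\nabla^2G_t=\Psi'\nabla^2F+M^{-1}\Psi''\nabla F\,\nabla F^T .
\]
By \eqref{psi} and \eqref{crude}, the terms containing $d$ have Hilbert--Schmidt norm at most
\[
M^{-1}|\Psi''|\big(2|\nabla F||d|+|d|^2\big)\le C\Psi'\big(m^{3/4}\cE^{-1/2}+m^{3/2}\cE^{-1}\big)\le C\Psi'm^{1/4}.
\]
So $\Theta^{G_t}$ differs from $B-\diag B$ by at most $C\Psi'm^{1/4}+O_K(M^{-1/2})$ in that norm. Since $0\preceq B\preceq\Psi'\nabla^2F$, we have $B_{ii}\le C\Psi'm^{3/4}$. The $i$-th row of $B$ has squared norm at most $\|B\|B_{ii}\le C\Psi'^2m^{3/4}$. Finally $\Psi'm^{1/4}\le CL_t^{1/4}$ by \eqref{psi}. Thus $G_t$ is $(CL_t^{1/4}+O_K(M^{-1/2}))$-tame.

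The bound $\partial_i^2G_t\le CL_t^{1/4}$ holds on all of $[-1,1]^N$, and $|\nabla G_t|\le2\Psi'\sqrt{M\cE}\le C\sqrt{ML_t}$. Hence $(\sum_i(\Delta_iG_t)^2)^{1/2}\le CL_t^{1/4}\sqrt M$. Both assertions now follow from $\int_0^\infty tL_t^{1/4}dt<\infty$.
\end{proof}

Set $b_0=1/(20C_1)$, which does not depend on $K$. Let $\mu_b\propto e^{-bG}$ be the Gibbs measure on $\{\pm1\}^N$, with mean $\langle\cdot\rangle_b$.

\begin{lemma}\label{truncation}
For $0\le b\le2b_0$ and large $N$,
\[
\var_{\mu_b}(G)\le CN,\qquad0\le\langle Q_W-G\rangle_b\le Ce^{-K}N+C_K\sqrt N .
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemmas \ref{poincare} and \ref{tame}. These lemmas also apply after a linear function is added to $bG$. So $a\cdot\sigma$ has variance at most $2|a|^2$ under every linear tilt of $\mu_b$. As $\mu_b$ is even, $\langle e^{a\cdot\sigma}\rangle_b\le e^{|a|^2}$. Using $r(z)\le1+|\operatorname{Re}z|+|\operatorname{Im}z|$, we obtain $\langle e^{2r((W\sigma)_p)}\rangle_b\le4e^{10}$, and hence $\langle\cE_t\rangle_b\le L_t$. Consequently $\cE_t-\Psi_t(\cE_t)\le|\cE_t-\langle\cE_t\rangle_b|$, which has mean $O(M^{-1/2})$ by Lemma \ref{poincare} and \eqref{differences}. Insert these bounds into
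\[
Q_W-G=12M\int_K^\infty t\,\cE_t\,dt+12M\int_0^Kt\big(\cE_t-\Psi_t(\cE_t)\big)\,dt.\qedhere
\]
\end{proof}

\section{Relative entropy}\label{entropy}

Fix $K$, $b\in(0,b_0]$ and $\theta\in(0,1)$. Let $S$ be a random subset of $\{0,\dots,N-1\}$ containing each element independently with probability $\theta$. Write $\sigma_{S^c}$ for $\sigma$ with its coordinates in $S$ set to zero. One step of our Markov chain draws a fresh $S$ and replaces the spins in $S$ by a sample $\tau\in\{\pm1\}^S$ from the product measure
\[
\pi(\tau)\propto\exp\big(-b\,\tau\cdot\nabla G(\sigma_{S^c})\big).
\]
Let $\sigma^{(n)}$ be the state after $n$ steps from the uniform distribution, and let $\nu_n$ be its law. We write $\KL$ for relative entropy.

\begin{theorem}\label{chain}
For large $N$ and all $n$,
\[
\KL(\nu_n\|\mu_b)\le C_KN\big((1-\theta^{9/8})^n+\theta^{1/8}\big).
\]
For fixed $n$, the quantity $N^{-1}\E G(\sigma^{(n)})$ has a universal limit.
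\end{theorem}

The proof rests on two lemmas. The first shows that exact resampling of $S$ removes a fraction $\theta^{9/8}$ of the relative entropy. It is the entropic independence argument of Anari, Jain, Koehler, Pham and Vuong \cite{A1}. Subscripts on measures denote marginals.

\begin{lemma}\label{contract}
If $\mu\propto e^{-V}$ with $V$ $\frac1{10}$-tame, then for every probability measure $\nu$,
\[
\E_S\KL(\nu_{S^c}\|\mu_{S^c})\le(1-\theta^{9/8})\KL(\nu\|\mu).
\]
\end{lemma}

\begin{proof}
Let $\alpha=8/9$, $g_i=d\nu_i/d\mu_i$ and $\ell(s)=\log\langle\prod_i(1+s(g_i-1))^\alpha\rangle$. Then $\ell(0)=\ell'(0)=0$. For $0\le s<1$ put $v_i=(g_i-1)/(1+s(g_i-1))$. We have
\[
\ell''(s)=\alpha^2\var\Big(\sum_iv_i\Big)-\alpha\sum_i\E v_i^2,
\]
with moments taken under a linear tilt of $\mu$. By Lemma \ref{poincare} this is at most zero, so $\ell(1)\le0$. The variational formula for relative entropy gives
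\begin{equation}\label{marginals}
\alpha\sum_i\KL(\nu_i\|\mu_i)\le\KL(\nu\|\mu).
\end{equation}

Put $k(S)=\KL(\nu\|\mu)-\KL(\nu_{S^c}\|\mu_{S^c})$. This is the conditional relative entropy of the spins in $S$ given $\sigma_{S^c}$. For $i\in S$, the difference $k(S)-k(S\setminus\{i\})$ is that of the single spin $\sigma_i$ given $\sigma_{S^c}$. Applying \eqref{marginals} to the conditional measures, we get
\[
\theta\frac d{d\theta}\E k(S)=\E\sum_{i\in S}\big(k(S)-k(S\setminus\{i\})\big)\le\frac98\,\E k(S).
\]
Integration from $\theta$ to $1$ yields $\E k(S)\ge\theta^{9/8}\KL(\nu\|\mu)$.
\end{proof}

The second lemma shows that using $\pi$ instead of the exact conditional law costs a higher power of $\theta$. Its last step follows Rudelson and Vershynin \cite{RV}.

\begin{lemma}\label{block}
Let $R(\tau)=G(\sigma_{S^c}+\tau)-\tau\cdot\nabla G(\sigma_{S^c})$ for $\tau\in\{\pm1\}^S$. For large $N$ and every $\sigma$,
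\[
\E_S(\max R-\min R)\le C_K\theta^{5/4}N .
\]
\end{lemma}

\begin{proof}
Let $F=F_*+12\int_0^Kt\,\Psi_t'(\cE_t(\sigma))F_t\,dt$, with the coefficients frozen at $\sigma$, and let $A=\nabla^2F(\sigma)$. Then $\nabla F(\sigma)=\nabla G(\sigma)$ and $\|A\|\le C_K$. Define
\[
D=\sup_w\sum_{i\in S}\big|\partial_iG(\sigma+w)-\partial_iG(\sigma)-A_{ii}w_i\big|,
\]
where $w$ is supported on $S$ and $\sigma+w\in[-1,1]^N$. We have
\[
R(\tau)-G(\sigma_{S^c})=\int_0^1\tau\cdot\big(\nabla G(\sigma_{S^c}+s\tau)-\nabla G(\sigma_{S^c})\big)\,ds .
\]
This is within $2D$ of $\frac12\sum_{i\in S}A_{ii}$, which does not depend on $\tau$. So it suffices to bound $\E D$. Since $D\le C_KN$ and $\P(|S|>2\theta N)\to0$, we may restrict to the event $|S|\le2\theta N$, on which $|w|^2\le8\theta N$.

Let $\eta$ have independent random signs on $S$ and zeros elsewhere. Symmetrization and the contraction principle \cite[Lemma 6.3 and Theorem 4.12]{LT} give, for every bounded $T\subset\R^N$,
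\begin{equation}\label{selector}
\E\sup_{v\in T}\sum_{i\in S}|v_i|\le\theta\sqrt N\sup_{v\in T}|v|+4\,\E\sup_{v\in T}|\eta\cdot v| .
\end{equation}
The vector in the definition of $D$ is the sum of three parts.

\emph{The part $\nabla G(\sigma+w)-\nabla F(\sigma+w)$.} By \eqref{crude}, each coefficient $\Psi_t'(\cE_t)$ changes by at most $C_K\sqrt\theta$ between $\sigma$ and $\sigma+w$. Also
\[
\sum_{i\in S}|\partial_iF_t(\sigma+w)|\le\sum_{i\in S}|\partial_iF_t(\sigma)|+C|S|,
\]
and the right side has mean at most $C\theta N$. This part contributes at most $C_K\theta^{3/2}N$.

\emph{The part $\nabla F(\sigma+w)-\nabla F(\sigma)-Aw$.} It is a restriction of $\operatorname{Re}W^*y$ for some $y$ with $|y_p|\le C_K\min(|(Ww)_p|,|(Ww)_p|^2)$. Hence $y$ lies in the deterministic set
\[
|y|\le C_K(\theta N)^{1/2},\qquad\|y\|_{4/3}\le C_K(\theta N)^{3/4}.
\]
For large $N$ we have $\E\|W\eta\|_4^4\le M(3\theta^2+\theta\max|W_{pj}|^2)\le4\theta^2M$. By \eqref{selector} and H\"older's inequality, this part contributes at most $C_K\theta^{5/4}N$.

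\emph{The part $(A-\diag A)w$.} We have $A-\diag A=4\,\E_JP_JAP_{J^c}$, where $P_J$ is the coordinate projection onto a uniformly random subset $J$. Given $J$, the sets $S\cap J$ and $S\setminus J$ are independent. The contribution is therefore at most $8\,\E\sup_{w'}\sum_{i\in S}|(Aw')_i|$, where $\|w'\|_\infty\le1$ and $w'$ is supported on an independent copy $S'$ of $S$. By \eqref{selector}, applied conditionally on $S'$, this is at most
\[
8\theta\sqrt N\,\|A\|\,\E|S'|^{1/2}+32\,\E\sum_{j\in S'}|(A\eta)_j|\le C_K\theta^{3/2}N.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{chain}]
Under $\mu_b$, the law of the spins in $S$ given $\sigma_{S^c}$ is proportional to $\pi e^{-bR}$. The relative entropy of $\pi$ with respect to it is at most $b(\max R-\min R)$. Convexity, the chain rule and the two lemmas give
\[
\KL(\nu_{n+1}\|\mu_b)\le(1-\theta^{9/8})\KL(\nu_n\|\mu_b)+C_K\theta^{5/4}N .
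\]
As $\KL(\nu_0\|\mu_b)\le C_KN$, the first assertion follows.

For the second, realize the chain with Gaussian noise. Let $\sigma^{(0)}_j=\mathbf1_{j<N}\operatorname{sign}\xi^1_j$. At each step take two unused noise vectors $\zeta,\zeta'$. Choose $s$ with $\P(|\zeta_j|\le s)=\theta$, and note that $\operatorname{erf}(\zeta'_j/\sqrt2)$ is uniform on $[-1,1]$. Put
\begin{gather*}
X_j=\sigma^{(n)}_j\mathbf1_{|\zeta_j|>s},\qquad h=-b\nabla G(X),\\
\sigma^{(n+1)}_j=X_j+\mathbf1_{j<N}\mathbf1_{|\zeta_j|\le s}\operatorname{sign}\big(\tanh h_j-\operatorname{erf}(\zeta'_j/\sqrt2)\big).
\end{gather*}
We show by induction that these vectors are approximable. Approximability is preserved by Lipschitz operations and by approximation in mean square per coordinate.

Since $\zeta,\zeta'$ are Gaussian and $\zeta'$ is independent of $h$, we may replace the signs by bounded smooth odd functions, and the indicators of $\zeta_j$ by bounded smooth even functions. The mean square error is arbitrarily small, uniformly in $M$ and $W$. In the formula for $X_j$ we may write $\sin(\pi\sigma_j^{(n)}/2)$ for $\sigma_j^{(n)}$, so that all resulting operations of type (O2) have bounded gradients. In the open model, $\mathbf1_{j<N}$ multiplies bounded entries, and may be replaced by $\chi(j/M)$ with $\chi$ close to $\mathbf1_{[0,1/2)}$ in $L^2$.

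It remains to pass from $X$ to $h$. We have $\nabla G(X)=W^*\omega(WX)$ with
\[
\omega=\nabla f_*+12\int_0^Kt\,\Psi_t'(\cE_t(X))\nabla f_t\,dt .
\]
By Theorem \ref{averages}, each $\cE_t(X)$ tends in $L^1$ to a universal constant. Substituting these constants gives a Lipschitz operation of type (O3). The error tends to zero in mean square per coordinate, by \eqref{crude} and dominated convergence.

Thus $\sigma^{(n)}$ is approximable. Theorem \ref{averages}, applied to $f_*$ and the $f_t$, completes the proof.
\end{proof}

\section{Free energy}\label{free}

\begin{proof}[Proof of Theorem \ref{universal}]
Fix $K$ and $0<\lambda\le b\le b_0$. The variance bound in Lemma \ref{truncation} gives $\log\langle e^{\pm\lambda(G-\langle G\rangle_b)}\rangle_b\le C\lambda^2N$. By the variational formula for relative entropy,
\[
|\E G(\sigma^{(n)})-\langle G\rangle_b|\le\lambda^{-1}\KL(\nu_n\|\mu_b)+C\lambda N .
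\]
Choose $\lambda$, then $\theta$, then $n$. By Theorem \ref{chain}, $N^{-1}\langle G\rangle_b$ is eventually within any given $\varepsilon$ of a quantity with a universal limit, so it has a universal limit itself. Integrating in $b$, we see that the same holds for $\Phi_{N,K}(b)=N^{-1}\log\E e^{-bG(\sigma)}$. By Jensen's inequality and Lemma \ref{truncation},
\[
0\le\Phi_{N,K}(b)-\Phi_N(b)\le bN^{-1}\langle Q_W-G\rangle_b\le Ce^{-K}+o(1).
\]
Letting $K\to\infty$ shows that $\Phi_N(b)$ has a universal limit.

Finally, $0\le\Phi_{N,K}''\le C$ with $C$ independent of $K$. Hence $\Phi$ is continuously differentiable and the derivatives converge. In particular $\Phi'(0)=-\lim_K\lim_NN^{-1}\E G(\sigma)$, which has the stated value by Lemma \ref{truncation} with $b=0$.
\end{proof}

Put $\beta_0=b_0/2$. By \eqref{energy}, $\varphi(\beta)=\beta+\Phi(\beta M/N)$ exists and is continuously differentiable on $[0,\beta_0]$. Also $\varphi'(0)=-1$, because $\E H_N(\sigma)=N+O(1)$. To identify $\varphi$ we average over rotations. No second moment computation is needed, since Theorem \ref{universal} holds for \emph{every} admissible sequence.

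\begin{lemma}\label{sphere}
Let the partitions $\mathcal B$ satisfy $\min|B|\ge\sqrt N$, and in the open model also $\max|B|=o(N)$. Then $N^{-1}\log Z_N^{\mathcal B}(\beta)\to\varphi(\beta)$ for $0\le\beta\le\beta_0$.
\end{lemma}

\begin{proof}
Let $O$ be block diagonal, with independent Haar orthogonal blocks on the intervals $B\in\mathcal B$ and the identity on the padding. All such matrices satisfy $\|O\Lambda-\Lambda O\|\le C\max|B|/M$, so (A2) holds. Let $\mathcal G_N$ be the set of those that satisfy the bounds in (A1), and let $Z(O)=\E_\sigma e^{-\beta H_N(O\sigma)}$. Applying Theorem \ref{universal} to the maximizers and minimizers of $Z$ on $\mathcal G_N$, we get
\begin{equation}\label{uniform}
Z(O)=e^{N\varphi(\beta)+o(N)}\qquad\text{uniformly in }O\in\mathcal G_N .
\end{equation}

For fixed $\sigma$, the vector $x=O\sigma$ is uniform on $\mathbb S_{\mathcal B}$. We claim that $\P(O\in\mathcal G_N\mid O\sigma=x)\ge1/2$ for large $N$ and all $\sigma,x$. Let $j\in B$ and $n=|B|$, and let $x_B$ be the restriction of $x$ to $B$. Given $x$, the $j$-th column of $O$ is $\sigma_jx_B/n+\sqrt{1-1/n}\,v$, where $v$ is uniform on the unit sphere of $x_B^\perp\subset\R^B$. Hence
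\[
|\sqrt MW_{pj}|\le1+|\hat v_p|,\qquad\hat v=\sqrt M\,Uv .
\]
Each $\hat v_p$ is a linear form in $v$ of norm at most $\sqrt n$. So $\P(|\hat v_p|>s)\le Ce^{-s^2/C}$, and $\E|\hat v_p|^8\le105(n/(n-1))^4\le2^8$. The function $v\mapsto M^{-1/8}\|\hat v\|_8$ thus has mean at most $2$. It is $n^{3/8}$-Lipschitz, by interpolation between $\ell^2$ and $\ell^\infty$. By concentration on the sphere \cite{V}, it exceeds $9$ with probability at most $Ce^{-n^{1/4}/C}$. A union bound over $p$ and $j$ proves the claim.

The claim gives $\P(O\in\mathcal G_N)\ge1/2$ and
\[
\tfrac12Z_N^{\mathcal B}(\beta)\le\E\big[Z(O)\mathbf1_{O\in\mathcal G_N}\big]\le Z_N^{\mathcal B}(\beta).
\]
Together with \eqref{uniform}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Only (i) remains, and we may assume $\beta>0$. Apply Lemma \ref{sphere} with a single block. Write $x=\sqrt Ng/|g|$ with $g$ standard Gaussian, so that $x$ is independent of $|g|$. The variables $|(Ug)_p|^2=|(Ug)_{-p}|^2$, $0<p<N/2$, are independent and standard exponential, and at most two real modes remain. Thus for fixed $\lambda$,
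\begin{gather*}
\E\,e^{-\beta Q_U(g)+\lambda(|g|^2-N)/2}=J(\lambda)^{N/2}e^{O(1)},\\
J(\lambda)=\int_0^\infty e^{-s-2\beta s^2+\lambda(s-1)}\,ds .
\end{gather*}
Let $\lambda$ minimize $J$, so that $s$ has mean $1$ under the normalized integrand.

The event $1-\varepsilon\le|g|^2/N\le1$ has probability tending to $1/2$, and on it $Q_U(x)\ge Q_U(g)$. Under the tilted product measure, the event $1\le|g|^2/N\le1+\varepsilon$ has probability tending to $1/2$ by the central limit theorem, and on it $Q_U(x)\le Q_U(g)$. These two facts give the upper and the lower bound in
\[
\big|\log\E e^{-\beta Q_U(x)}-\tfrac N2\log J(\lambda)\big|\le|\lambda|\varepsilon N+O(1).
\]
Hence $\varphi(\beta)=\beta+\frac12\min\log J$, which is \eqref{mpr} after a shift of $\lambda$ by $4\beta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
Put $u_0=-\varphi'(\beta_0)$ and let $u_0<u<1$. Markov's inequality gives the upper bound, and $I(u)>0$ because $\varphi'(0)=-1$. For the lower bound take $u'\in(u_0,u)$ and $\beta\in(0,\beta_0)$ with $\varphi'(\beta)=-u'$. Since $\varphi$ is differentiable, $H_N/N\to u'$ in probability under the measure proportional to $e^{-\beta H_N}$. Hence $\P(H_N\le uN)\ge\exp(N(\varphi(\beta)+\beta u')-o(N))$. Now let $u'\uparrow u$.

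It remains to show $u_0<1$. By convexity it is enough that $\varphi(\beta_0)>-\beta_0$. We use Theorem \ref{main}(ii) with $\lceil\log N\rceil$ intervals of nearly equal length. Let $\gamma$ be the standard Gaussian law on $\R$, and choose a bounded even $\chi$ with $\int\chi\,d\gamma=\int s^2\chi\,d\gamma=0$ and $\int s^4\chi\,d\gamma=-1$. For small $t>0$ let $y=\sum_{p<N}\eta_pv_p$, where the $\eta_p$ are independent with law $(1+t\chi)\gamma$, and
\[
v_p(j)=N^{-1/2}\big(\cos(2\pi pj/N)+\sin(2\pi pj/N)\big)
\]
is an orthonormal basis of $\R^N$. The frequency $pM/N$ alone shows that $Q_U(v_p)\ge1/16$. The $\eta_p$ have fourth cumulant $-t$, so
\[
\frac MN\E Q_U(y)=2N+O(1)-\frac MN\,t\sum_pQ_U(v_p)\le(2-t/16)N+O(1).
\]
Define $x\in\mathbb S_{\mathcal B}$ by $x_B=\sqrt{|B|}\,y_B/|y_B|$. By the Hanson--Wright inequality \cite{V}, all the factors $\sqrt{|B|}/|y_B|$ are within $N^{-1/4}$ of $1$, except with probability $O(N^{-2})$. Moreover $\E Q_U(y_B)\le CN$, and always $Q_U(x)\le N^2$. The triangle inequality for $Q_U^{1/4}$ now gives $\E H_N(x)\le(1-t/16+o(1))N$.

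The law of $y$ has relative entropy at most $Ct^2N$ with respect to $\gamma^N$. So the law of $x$ has relative entropy at most $Ct^2N$ with respect to the uniform measure on $\mathbb S_{\mathcal B}$. The variational formula yields $\varphi(\beta_0)\ge-\beta_0(1-t/16)-Ct^2$, which exceeds $-\beta_0$ for small $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{transition}]
For $\beta>0$ the function minimized in \eqref{mpr} is analytic, has positive second derivative in $\lambda$, and tends to infinity with $|\lambda|$. So $\varphi_{\rm per}$ is real analytic on $(0,\infty)$. By Theorem \ref{main}, an analytic subsequential limit would equal $\varphi_{\rm per}$ on all of $(0,\infty)$.

Taking $\lambda=1$ for an upper bound, and restricting the integral to $|s-1|\le\beta^{-1/2}$ for a lower bound, we find $\varphi_{\rm per}(\beta)=-\frac14\log\beta+O(1)$ as $\beta\to\infty$. On the other hand,
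\[
2^{-N}e^{-\beta\min H_N}\le Z_N(\beta)\le e^{-\beta\min H_N}.
\]
Every subsequential limit therefore stays within $\log2$ of a linear function, which $\varphi_{\rm per}$ does not.
\end{proof}

\section{Extension to Boolean functions}\label{extension}

The argument uses little about the cyclic group. Let $N=2^n$, index the spins by $\mathbb F_2^n$, and define $c_k$, $H_N$ and $Z_N$ with the addition of this group.

\begin{theorem}
For $0\le\beta\le\beta_0$, with $g$ a standard Gaussian variable,
\[
\lim_{n\to\infty}N^{-1}\log Z_N(\beta)=\min_{\lambda\in\R}\log\E\exp\big(-\beta(g^2-1)^2+\lambda(g^2-1)\big).
\]
\end{theorem}

\begin{proof}
Identity \eqref{energy} holds with $M=N$ and $U$ the Walsh--Hadamard matrix, so that $W=UO$ is real. In Definition \ref{defdiagram} omit the signs and the integers. In Lemma \ref{reduction}, Case I is unchanged. In Cases II and III, the identities $W^TW=WW^T=I$ delete the vertex of degree two and identify its neighbours.

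The remaining steps of the periodic case, up to and including Lemma \ref{sphere}, use only three properties: $U$ is unitary, its entries have modulus $M^{-1/2}$, and (O3) produces real vectors. All three hold here. In the proof of Theorem \ref{main}(i), the exponential variables are replaced by the squares of $N$ independent standard Gaussian variables, which gives the stated formula.
\end{proof}

\end{document}
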